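\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}

\renewcommand{\phi}{\varphi}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sF}{\mathsf{F}}

\title[Jordan subgroups of topological full groups]
{Jordan subgroups and maximal subgroups of topological full groups of shifts of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

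\begin{abstract}
We prove a theorem of O'Nan--Scott type for topological full groups of irreducible one-sided shifts of finite type, including Thompson's group $V$. A subgroup is called Jordan if there are arbitrarily small open sets on which its rigid stabilizers act minimally. Every Jordan subgroup not containing the commutator subgroup preserves an open subgroupoid, a totally disconnected factor, a circle factor, a dendrite factor or a locally finite tree. We deduce that any subgroup realizing all pairs of germs contains the commutator subgroup. Hence every maximal subgroup of $V$, Jordan or not, is determined by its germs at pairs of points. Finally, an example over the boundary of a free group shows that the classification fails in general without the Jordan hypothesis.
\end{abstract}

\maketitle

\section{Introduction}

Maximal subgroups of Thompson's group $V$ and its relatives are usually found by choosing a structure on the Cantor set and proving that its stabilizer is maximal. We study the converse problem: which structures must a proper subgroup preserve? For finite symmetric groups, this is the subject of the O'Nan--Scott theorem.

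Belk, Bleak, Quick and Skipper \cite{BBQS25} regard stabilizers of type systems as the intransitive and imprimitive subgroups of $V$, and ask about the primitive ones. Thompson's group $T$ is a primitive example \cite{BBQS24}. Grigorchuk and Vorobets \cite{GV26} develop a similar analogy for ample groups. Matui constructs maximal subgroups from factor maps, closed sets and open subgroupoids \cite{Ma26a,Ma26b,Ma26c}, and describes the fully amplified maximal subgroups for shifts of finite type \cite[Section 6]{Ma26c}. That description starts from a proper groupoid of germs, so it does not reach the subgroups which realize every germ.

Throughout the paper, $\cH$ is the groupoid of an irreducible one-sided shift of finite type whose unit space $X$ is a Cantor set. Its topological full group is $\sF(\cH)$, with commutator subgroup $\sD(\cH)$. For the full $2$-shift both groups equal $V$.

For $G\subset\sF(\cH)$ and an open set $J\subset X$, let $G_J$ be the group of elements of $G$ with support in $J$. We call a nonempty open set $J$ a \emph{Jordan set} if $G_J$ acts minimally on $J$. We call $G$ a \emph{Jordan subgroup} if it has Jordan sets of arbitrarily small diameter. This property passes to overgroups. It holds for Thompson's groups $F$ and $T$, and for the maximal subgroups constructed in \cite{BBQS25,Ma26c}. Consider the following conditions on $G$.
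\begin{itemize}
\item[(S1)] $G$ normalizes a wide open subgroupoid $\cK$ with $X\neq\cK\neq\cH$.
\item[(S2)] $G$ preserves a Boolean algebra of clopen sets which is neither $\{\emptyset,X\}$ nor the algebra of all clopen sets.
\item[(S3)] There is an equivariant continuous map from $X$ onto a circle with a $G$-action.
\item[(S4)] There is an equivariant continuous map from $X$ onto a nondegenerate dendrite with a $G$-action.
\item[(S5)] $G$ acts on a locally finite tree whose boundary is equivariantly homeomorphic to $X$.
\end{itemize}
For $V$, condition (S1) says that $G$ preserves a nontrivial type system. The models for (S3)--(S5) are $T$, the dendrite groups of Tarocchi \cite{Ta}, and the intersections of Higman--Thompson groups with automorphism groups of trees.

\begin{maintheorem}\label{intro:jordan}
Let $G\subset\sF(\cH)$ be a Jordan subgroup. Then $G$ contains $\sD(\cH)$ if and only if it satisfies none of \textup{(S1)--(S5)}.
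\end{maintheorem}

This combines Theorem~\ref{thm:main} and Lemma~\ref{lem:exclusion}. When (S1) and (S2) fail, the Jordan sets define a canonical factor $Q$ of $X$. We show that $Q$ is a circle, a dendrite or $X$ itself. In the last case, $G$ preserves a tree if its elements of small support all have finite order, and contains $\sD(\cH)$ otherwise. No finite generation or transitivity is assumed.

\begin{maincorollary}\label{intro:maximal}
Let $\sD(\cH)\subset\Gamma\subset\sF(\cH)$, and let $M$ be a maximal subgroup of $\Gamma$ which is Jordan and does not contain $\sD(\cH)$. Then $M$ is the full stabilizer in $\Gamma$ of a structure as in \textup{(S1)--(S5)}. In particular, a maximal Jordan subgroup of $V$ is the stabilizer of a type system, a totally disconnected factor, a circle factor, a dendrite factor or a locally finite tree.
\end{maincorollary}

Theorem~\ref{intro:jordan} also gives information on arbitrary subgroups. We say that $G$ is \emph{doubly transitive on germs} if any two arrows of $\cH$ with distinct sources and distinct ranges are germs of one element of $G$.

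\begin{maintheorem}\label{intro:pairs}
A subgroup of $\sF(\cH)$ contains $\sD(\cH)$ if and only if it is doubly transitive on germs. Consequently, if $\sD(\cH)\subset\Gamma\subset\sF(\cH)$ and $M$ is any maximal subgroup of $\Gamma$ not containing $\sD(\cH)$, then
\[
M=\{g\in\Gamma\mid\text{for all $x,y\in X$, some element of $M$ agrees with $g$ near $x$ and $y$}\}.
\]
\end{maintheorem}

This is proved in Section~\ref{sec:pairs}. Fully amplified subgroups are those determined by their germs at single points. Theorem~\ref{intro:pairs} says that two points suffice for every maximal subgroup of $V$. Thus each of them is cut out by a proper open subgroupoid of $\cH\times\cH$ over the space of pairs of distinct points. The theorem contains the criterion \cite[Theorem 8.5]{BBQS25}, which assumes double transitivity on whole cones. Other generation criteria for $V$ are given in \cite{BDHH}.

Our last result shows that a hypothesis is needed in Theorem~\ref{intro:jordan}.

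\begin{maintheorem}\label{intro:exotic}
There exist a groupoid $\cH$ as above, a group $\Gamma$ with $\sD(\cH)\subset\Gamma\subset\sF(\cH)$, and a maximal subgroup of $\Gamma$ which does not contain $\sD(\cH)$ and satisfies none of \textup{(S1)--(S5)}.
\end{maintheorem}

Here $\cH$ comes from the boundary action of a free group. We do not know whether $V$ itself has such a maximal subgroup, and we do not determine which stabilizers in (S2)--(S5) are maximal.

The terminology and the use of overlapping Jordan sets come from the theory of Jordan permutation groups of Adeleke, Neumann and Macpherson \cite{AN96,AM96}. Their classification includes Steiner systems, several limit structures and all highly transitive groups. Here compactness and the dynamics of prefix replacements remove the first two and identify the last. The final step of our proof uses the vigorous property of \cite{BEH24} and three-cycle calculations like those in \cite[Section 6]{Ma26c}. The tree is obtained from \cite{CD14,CCMT15}, by a counting argument in the spirit of Bowditch's cross-ratios \cite{Bo98}.

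Section~\ref{sec:prelim} collects the preliminaries. Section~\ref{sec:factor} constructs the factor $Q$. Sections~\ref{sec:connected} and~\ref{sec:disconnected} treat the connected and totally disconnected cases. Section~\ref{sec:pairs} completes the proofs of the first three results, and Section~\ref{sec:example} proves Theorem~\ref{intro:exotic}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Topological full groups}

We follow the conventions of \cite[Section 2]{Ma26c}. Thus $X$ is the space of infinite paths in a finite strongly connected graph which is not a cycle, and $Z(\mu)$ is the cylinder of a finite path $\mu$. The bisections $Z(\nu,\mu)$, which implement the prefix replacements $\mu z\mapsto\nu z$, form a basis for $\cH$. The groupoid $\cH$ is minimal and effective.

For $g\in\sF(\cH)$, we write $[g,x]\in\cH$ for its germ at $x$. The support $\supp(g)$ is the clopen set where this germ is nontrivial. We say that $g$ has \emph{small support} if $\supp(g)\neq X$. A set \emph{crosses} $U$ if it meets both $U$ and its complement. For a space $Y$, let $Y^{(k)}$ be the space of $k$-tuples of distinct points.

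Let $B$ be clopen, and let $\theta_1,\theta_2$ be maps on $B$ given by compact open bisections, with $B,\theta_1B,\theta_2B$ disjoint. The \emph{three-cycle} $(B,\theta_1B,\theta_2B)$ permutes these three copies of $B$ cyclically and fixes the rest of $X$. We use three known facts.
\begin{itemize}
\item The three-cycles generate $\sD(\cH)$; see \cite[Section 4]{Ne19} and \cite[Section 6]{Ma26c}.
\item A compact open bisection whose source and range are proper subsets of $X$ extends to an element of $\sD(\cH)$ \cite[Lemma 2.10 (2)]{Ma26a}.
\item $\sD(\cH)$ and $\sF(\cH)/\sD(\cH)$ are finitely generated \cite[Corollaries 6.24 and 6.25]{Ma15}.
\end{itemize}

\subsection{Dynamics}

We call $f\in\sF(\cH)$ \emph{hyperbolic} if $\supp(f)$ contains disjoint nonempty finite sets $A,R$ of fixed points with the following properties. On $\supp(f)\setminus R$, the sequence $f^n$ converges locally uniformly to a locally constant map onto $A$. The same holds for $f^{-n}$ with $A$ and $R$ interchanged. The points of $A$ and $R$ are the \emph{attractors} and \emph{repellers}. They are the only fixed points in $\supp(f)$. The \emph{basin} of one of them is the open set of points converging to it under $f^n$ or $f^{-n}$, respectively.

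Every element of infinite order has a hyperbolic positive power. For $V$ this follows from Brin's revealing pairs \cite[Section 10]{Br04}. In general, a homeomorphism conjugates $\sF(\cH)$ into $V$ \cite[Section 8.2]{Ma26c}.

Recall that a pair of points is \emph{proximal} if its orbit closure meets the diagonal. If an action on a compact space is minimal and all pairs are proximal, then every finite set can be moved into every nonempty open set.

\begin{lemma}\label{lem:compress}
\begin{enumerate}
\item Let $f_1,\dots,f_k$ be hyperbolic. Let $D$ be a closed set which is covered by their supports and contains none of their repellers. Then $g_nD$ converges to a finite set in the Hausdorff metric, for some sequence $g_n\in\langle f_1,\dots,f_k\rangle$.
\item Let $O$ be clopen, and let $L\subset\sF(\cH)_O$ act minimally and proximally on $O$. Suppose that $L$ has an element of infinite order. Then for all nonempty open $U,W\subset O$, there is $g\in L$ with $g(O\setminus U)\subset W$.
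\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $D_0:=D$ and $D_i:=\lim_nf_i^nD_{i-1}$. By induction, $D_i$ is the union of a finite set and $D\setminus\bigcup_{j\leq i}\supp(f_j)$. So $D_k$ is finite, and it lies in the orbit closure of $D$.

(2) Cover $O$ by the supports of finitely many conjugates of a hyperbolic element. After a simultaneous conjugation, all their repellers lie in $U$. Apply (1) to $O\setminus U$, and move the resulting finite set into $W$.
\end{proof}

We refer to the conclusion of (2) as \emph{extreme proximality}.

\begin{lemma}\label{lem:periodic}
Let $D\neq\emptyset$ be a union of cylinders of length $\ell$, and let $\phi:D\to D$ be a prefix replacement on each of them. Then $\phi$ has a periodic point.
\end{lemma}

\begin{proof}
Fix $x\in D$. Let $c_n$ be the total change of prefix length in the first $n$ replacements applied to $x$.

If $(c_n)$ is bounded below, then infinitely many $n$ satisfy $c_j\geq c_n$ for all $j\geq n$. Choose two of them, $n<n'$, such that $\phi^nx$ and $\phi^{n'}x$ have the same prefix $\mu$ of length $\ell$. The steps in between depend only on the first $\ell$ edges of $\phi^nx$. Hence $\phi^{n'-n}$ is a prefix replacement from $Z(\mu)$ onto a subcylinder.

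Otherwise, infinitely many $n$ satisfy $c_j>c_n$ for all $j<n$. Choose two of them with the same prefix $\mu$. The steps in between depend only on the first $\ell+c_n-c_{n'}$ edges of $\phi^nx$. Hence $\phi^{n'-n}$ is a prefix replacement from a subcylinder of $Z(\mu)$ onto $Z(\mu)$. In both cases it has a fixed point.
\end{proof}

\begin{theorem}[{\cite[Theorem D]{CD14}, \cite[Theorem 8.1]{CCMT15}}]\label{thm:CD}
Let $L$ be a noncompact, $\sigma$-compact, locally compact group acting continuously, faithfully and transitively on a Cantor set $X$. If the action on $X^{(3)}$ is proper, then $L$ acts on a locally finite tree whose boundary is equivariantly homeomorphic to $X$.
\end{theorem}

The cited theorems show that $L$ is a standard rank one group with boundary $X$. The Lie groups among these are excluded because their boundaries are spheres.

\section{The Jordan factor}\label{sec:factor}

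In Sections~\ref{sec:factor}--\ref{sec:disconnected}, $G$ is a Jordan subgroup satisfying neither (S1) nor (S2). The germs of $G$ form a nontrivial wide open subgroupoid normalized by $G$, so they exhaust $\cH$. In particular, $G$ acts minimally and has an element whose powers contract a cylinder to a point. Since (S2) fails, $G$ preserves no nontrivial clopen partition.

We use two elementary facts throughout. First, the union of a family of Jordan sets with connected intersection graph is a Jordan set. Second, every nonempty open set contains the closure of a Jordan set, because finitely many translates of any cylinder cover $X$. Translating by $G_J$, we see that each point of a Jordan set $J$ lies in a Jordan set whose closure is contained in $J$.

\begin{lemma}\label{lem:relation}
Write $x\preceq y$ if every Jordan set containing $y$ contains $x$. This is a closed $G$-invariant equivalence relation on $X$.
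\end{lemma}

\begin{proof}
It is an invariant preorder, and it is closed by the last observation. Suppose that $x\preceq y$, and that a Jordan set $J$ contains $x$ but not $y$. Since $G_J$ fixes $y$, closedness gives $x'\preceq y$ for all $x'\in J$. By compactness and Zorn's lemma, the preorder has maximal elements. They form an invariant set, so one of them, say $m$, lies in $J$. Then $m\preceq y$ implies $y\preceq m$, and hence $y\in J$. This is a contradiction.
\end{proof}

Let $\pi:X\to Q$ be the quotient map. We call the compact metrizable space $Q$ the \emph{Jordan factor}. Jordan sets are unions of fibers, and we also regard them as open subsets of $Q$. The two facts above remain true in $Q$. The clopen subsets of $Q$ form an invariant Boolean algebra. Hence either $Q$ is connected, or $\pi$ is injective and we write $Q=X$.

For an open set $Y\subset Q$, consider the Jordan sets with closure in $Y$. The unions of the connected components of their intersection graph are called the \emph{cells} of $Y$. Cells are pairwise disjoint Jordan sets. A finite set $F\subset Q$ is \emph{avoidable} if the cells of $Q\setminus F$ cover $Q\setminus F$. Sets with at most one point are avoidable. If two points lie in one cell of $Q\setminus F$, then they still do so after a small perturbation of $F$, since they are joined by a finite chain.

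\begin{lemma}\label{lem:open}
Let $Y\subset Q$ be open. Suppose that for all $(u,v)\in Y^{(2)}$, the point $u$ lies in a Jordan subset of $Y\setminus\{v\}$.
\begin{enumerate}
\item Every closed $G_Y$-invariant subset of $Y^{(2)}$ is open.
\item Distinct points of $Y$ have disjoint Jordan neighborhoods in $Y$.
\item Suppose that $Y$ is compact and is preserved by a group $L$ with $G_Y\subset L\subset G$. Suppose also that each point of $Y$ has a neighborhood which some sequence in $L$ contracts to a point. Then proximality for $L$ is an equivalence relation on $Y$ with open classes.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $(u,v)$ belong to such a set. Choose Jordan neighborhoods $J_u,J_v\subset Y$ with $v\notin\overline{J_u}$ and $u\notin\overline{J_v}$. Applying first $G_{J_u}$ and then $G_{J_v}$, we see that the set contains $(J_u\setminus\overline{J_v})\times(J_v\setminus\overline{J_u})$.

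(2) The pairs without such neighborhoods form a closed invariant set. It has empty interior, since every nonempty open set contains a Jordan set. By (1) it is empty.

(3) A pair is proximal if and only if some translate of it lies in one of the given neighborhoods. So the set of proximal pairs is open and contains the diagonal. By (1) it is also closed. Let $(x,y)$ and $(y,z)$ be proximal. Choose $g_n\in L$ with $g_nx,g_ny\to w$ and $g_nz\to w'$. By closedness, $(w,w')$ is proximal. It lies in the orbit closure of $(x,z)$, so $(x,z)$ is proximal.
\end{proof}

\begin{lemma}\label{lem:extreme}
The action of $G$ on $X$ is extremely proximal.
\end{lemma}

\begin{proof}
Choose a Jordan set $J$ inside a cylinder which $G$ contracts to a point. Its translates cover $Q$, so Lemma~\ref{lem:open} (3) applies to $Y=Q$ and $L=G$. The proximality classes form an invariant clopen partition, so there is only one. Thus any two points of $X$ can be moved into $J$, and are proximal. Now apply Lemma~\ref{lem:compress} (2).
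\end{proof}

In particular, every nonempty open subset of $X$ contains the complement of some Jordan set which is not dense.

We call $G$ \emph{locally periodic} if all its elements of small support have finite order.

\begin{proposition}\label{prop:avoid}
If some finite subset of $Q$ is not avoidable, then $Q$ is connected, $Q$ has a cut point, and $G$ is not locally periodic.
\end{proposition}

\begin{proof}
Let $F$ be such a set of least cardinality, so that $\#F\geq2$. Let $z\notin F$ lie in no cell of $Q\setminus F$. Choose distinct $w,y\in F$, and put $Y:=Q\setminus(F\setminus\{w\})$. The cells of $Y$ cover $Y$. For $u,v\in Y$, write $u\leq v$ if every Jordan subset of $Y$ containing $v$ contains $u$. This is a closed $G_Y$-invariant preorder, and $w\leq z$.

By the choice of $F$, Lemma~\ref{lem:open} (2) applies to $Y\cup\{y\}$. Of two disjoint Jordan sets, at least one misses $y$. Hence $\leq$ is antisymmetric, and $w<z$.

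Let $u<v$. Choose Jordan sets $J\ni u$ and $J'\ni v$ with closures in $Y$ and with $v\notin J$. Since $G_J$ fixes $v$, every point of $J$ is smaller than $v$. Thus $J\subset J'$, and we can choose
\[
g\in G_{J'}\quad\text{with}\quad gv\in J.
\]
Then $gv<v$, so $g$ has infinite order. It has small support, so $G$ is not locally periodic. We have also shown that $\{t\mid t<v\}$ is open and that $\{t\mid t\leq v\}$ is compact. If $Q$ is connected, it follows that $z$ is a cut point.

It remains to exclude $Q=X$. In that case, choose a clopen set $U$ with $w\in U$ and $z\notin U$. By compactness, there is a maximal element $u$ of $\{t\in U\mid t\leq z\}$, and a minimal element $v$ of $\{t\notin U\mid u\leq t\leq z\}$. Then $u<v$, and no point lies strictly between them. Take $J$ and $g$ as above for this pair. No point lies strictly between $v$ and a point of $G_Ju$, and this orbit is dense in $J$. However, every $t\in gJ$ satisfies $t<gv<v$, and $gJ\subset J$ because $gv\in J$. This is a contradiction.
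\end{proof}

\begin{proposition}\label{prop:periodic}
If $G$ is locally periodic, then $Q=X$, and there are distinct $p,q\in X$ such that $X\setminus\{p,q\}$ has infinitely many compact cells.
\end{proposition}

\begin{proof}
Every finite subset of $Q$ is avoidable by Proposition~\ref{prop:avoid}. Every hyperbolic element of $G$ has support $X$.

We first show that the attractors of a hyperbolic element $k\in G$ lie in one fiber of $\pi$. By passing to $k^{-1}$, the same then holds for its repellers. Suppose that $a,a'$ are attractors in different fibers. Using a Jordan set which contains $a$ but not $a'$, choose $h\in G$ such that $h$ is trivial near $a'$ and $ha$ is not an attractor. The elements $u_n:=k^{-n}hk^n$, $n\geq0$, are all trivial on a neighborhood $N$ of $a'$. Let $B$ be a clopen neighborhood of $a$ in its basin. We may assume that $B\cap N=\emptyset$. The sets $u_nB$ converge to a repeller $r$.

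Choose a Jordan set $J$ which is not dense and whose complement lies in $N\setminus\{r\}$. Choose $v\in G_J$ with $vr\in B$. For large $n$, the element $vu_n$ maps $B$ onto a proper subset of $B$, and it is trivial on $X\setminus\overline J$. This contradicts local periodicity.

Next, choose Jordan sets $J_+,J_-$ with disjoint closures, and nonempty clopen sets $U_\pm\subset J_\pm$. Choose $g\in G$ with $g(X\setminus U_-)\subset U_+$. It has infinite order, and after taking a power it is hyperbolic. It has an attractor in $U_+$ and a repeller in $U_-$. By the first step, its sets $A$ and $R$ of attractors and repellers lie in $J_+$ and $J_-$. The Jordan sets $g^nJ_+$ contain $A$ and converge to $A$, so $A$ is a whole fiber. The same holds for $R$. Let $p$ and $q$ be the corresponding points of $Q$.

Choose a clopen neighborhood $N$ of $A$ with $gN\subset N$ and $N\cap R=\emptyset$. The $g$-translates of the compact set $N\setminus gN$ partition $X\setminus(A\cup R)$. Only finitely many cells of $Q\setminus\{p,q\}$ meet $N\setminus gN$. A noncompact cell $W$ meets infinitely many of its translates, and is therefore invariant under a power of $g$. Suppose that such a cell exists, and replace $g$ by that power.

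Put $D:=W\cap(N\setminus gN)$. Since $G_W$ acts minimally on $W$, we can partition $D$ into cylinders, each of which is sent into $gD$ by some $h\in G_W$. Let $\phi:D\to D$ be given by $g^{-1}h$ on each piece. By Lemma~\ref{lem:periodic}, we have $\phi^mx=x$ for some $x\in D$ and $m\geq1$. Since $g$ normalizes $G_W$, an element $k=g^{-m}h'$ with $h'\in G_W$ fixes $x$. It agrees with $g^{-m}$ near $A\cup R$. So it has a hyperbolic power, for which the points of $R$ are attractors and the points of $A$ are repellers. The fixed point $x$ is an attractor or a repeller in a third fiber. This contradicts the first step.

Thus all cells are compact. Hence $Q$ is disconnected, and $Q=X$. The $g$-translates of a cell give infinitely many cells.
\end{proof}

\section{Connected Jordan factors}\label{sec:connected}

We show that a connected Jordan factor has finite separating sets. The Jordan sets then determine its topology.

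\begin{proposition}\label{prop:connected}
If $Q$ is connected, then it is a circle or a dendrite.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:periodic}, $G$ contains a hyperbolic element $f$ of small support. A fiber of $\pi$ crossing $\supp(f)$ contains a point fixed by $f$. It is therefore $f$-invariant, and so it contains an attractor or a repeller. Hence only finitely many fibers cross $\supp(f)$. The clopen sets crossed by only finitely many fibers form an invariant Boolean algebra. So every clopen set has this property.

Let $z\in Q$, and let $U$ be a clopen neighborhood of $\pi^{-1}(z)$. The boundary of the open set $Q\setminus\pi(X\setminus U)$ lies in the finite set $\pi(U)\cap\pi(X\setminus U)$. Thus $Q$ has a basis of open sets with finite boundary. Such a continuum is locally connected, and its connected open subsets are arcwise connected \cite[Chapters VIII and X]{Na92}.

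Suppose first that $Q$ has a cut point. We show that $Q$ contains no simple closed curve, so that it is a dendrite. Let $c$ be such a curve. Choose a Jordan set $J$ crossing $c$ in the sense that $c\cap J\neq\emptyset$ and $c\not\subset J$. By minimality, $J$ contains a cut point $z$. Write $Q\setminus\{z\}=O\sqcup O'$ with $O,O'$ nonempty and open and $c\subset O\cup\{z\}$. Since $z\in\overline{O'}$, some $g\in G_J$ moves a point of $c$ into $O'$. The curve $gc$ also contains $c\setminus J\subset O$. This is impossible, because $gc\setminus\{z\}$ is connected.

Now suppose that $Q$ has no cut point. By Proposition~\ref{prop:avoid}, all finite sets are avoidable. Let $F$ be a minimal finite set disconnecting $Q$, and let $x\in F$. The open set $Y:=Q\setminus(F\setminus\{x\})$ is connected. Choose $y,z$ in different connected components of $Y\setminus\{x\}$, and an arc $I\subset Y$ joining them. Let $J\subset Y\setminus\{y,z\}$ be a Jordan neighborhood of $x$. Every point of $G_Jx$ separates $y$ from $z$ in $Y$, and so lies on $I$. Hence $J\subset I$, and $Q$ has an open subset homeomorphic to an open interval. By minimality, $Q$ is a compact connected $1$-manifold.
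\end{proof}

\section{Totally disconnected Jordan factors}\label{sec:disconnected}

Throughout this section, $Q=X$. By Proposition~\ref{prop:avoid}, every finite set is avoidable.

\subsection{Jordan neighborhoods}

We first show that the Jordan sets form a basis. The next lemma excludes configurations resembling an arc.

\begin{lemma}\label{lem:twosided}
For finite $F\subset X$, no point of $F$ lies in the closures of two different cells of $X\setminus F$.
\end{lemma}

\begin{proof}
Suppose that $x\in F$ does. Choose $y$ and $z$ in the two cells, and put $Y:=X\setminus(F\setminus\{x\})$. For $t\in Y\setminus\{y,z\}$, let $L(t)$ and $R(t)$ be the cells of $Y\setminus\{t\}$ containing $y$ and $z$. Let $\Omega$ be the set of those $t$ for which $L(t)\neq R(t)$ and $t$ lies in both closures. It contains $x$ and is invariant under $G_{Y\setminus\{y,z\}}$.

Let $t,t'\in\Omega$ be distinct. If $t'\notin L(t)$, then $t'$ is not in the closure of $L(t)$, so $L(t)\subset L(t')$. A Jordan neighborhood of $t$ with closure in $Y\setminus\{t'\}$ meets $L(t)$, so also $t\in L(t')$. The same holds for $R$. Since $L(t')\neq R(t')$, the point $t'$ lies in exactly one of $L(t)$ and $R(t)$. It follows that
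\[
t<t'\ :\iff\ t\in L(t')\iff t'\in R(t)
\]
defines a linear order on $\Omega$.

Choose a Jordan neighborhood $J$ of $x$ with closure in $Y\setminus\{y,z\}$. Then $\Omega$ is dense in $J$. Take $t_1<t_2$ in $\Omega\cap J$, and let $I:=\{t\in\Omega\mid t_1\leq t\leq t_2\}$. We have $I\subset\overline J$, because $J$ lies in one cell of $Y\setminus\{t\}$ when $t\notin\overline J$. Choose a clopen set $U$ with $t_1\in U$ and $t_2\notin U$. Put $I_1:=I\cap U$, and let $I_2$ be the set of points of $I$ larger than all points of $I_1$. Let $u$ be a cluster point of the increasing net $I_1$, and $v$ a cluster point of the decreasing net $I_2$. Then $u,v\in\overline J$, $u\in U$ and $v\notin U$.

Let $t\in\Omega\setminus\{u,v\}$. If $t$ is smaller than a point of $I_1$, then $u,v\in R(t)$. If it is larger than a point of $I_2$, then $u,v\in L(t)$. Otherwise $t$ is the maximum of $I_1$ or the minimum of $I_2$, so $t\in\{u,v\}$, which we excluded. Thus $u$ and $v$ lie in one cell of $Y\setminus\{t\}$ for every $t\in\Omega\setminus\{u,v\}$.

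Let $J'\subset Y\setminus\{y,z,v\}$ be a Jordan neighborhood of $u$. The last statement remains true with $u$ replaced by any point of the dense subset $G_{J'}u$ of $J'$. But $J'$ contains a point $t\in\Omega$. One of $L(t)$ and $R(t)$ misses $v$, and it meets $J'$ in a nonempty open set. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:basis}
The Jordan sets form a basis for the topology of $X$. Moreover, let $D$ be closed, let $x\notin D$, and let $U,W$ be disjoint nonempty open sets. Then there is $h\in G$ with $hx\in U$ and $hD\subset W$.
\end{proposition}

\begin{proof}
Call a point \emph{good} if it has arbitrarily small Jordan neighborhoods. The good points form an invariant set, which is dense by Baire's theorem. We show that every point is good.

Suppose first that $X\setminus F$ is a single cell for every finite $F$. We can then move the points of a finite set one at a time into prescribed open sets, by elements which are trivial near the other points. By Proposition~\ref{prop:periodic}, $G$ contains a hyperbolic element of small support. Let $D$ be closed and $x\notin D$. For $d\in D$, some conjugate $f_d$ of this element is trivial near $x$, and has $d$ in its support but not as a repeller. By moving its repellers, we may assume that none of them lies in $D$. Finitely many of these supports cover $D$. By Lemma~\ref{lem:compress} (1), there are $g_n\in G$, all trivial on one neighborhood of $x$, such that $g_nD$ converges to a finite set $F\not\ni x$. Let $J\ni x$ be a Jordan set with $\overline J\cap F=\emptyset$. For large $n$, the Jordan set $g_n^{-1}J$ contains $x$ and misses $D$. So $x$ is good.

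Now suppose that two points $y,z$ lie in different cells of $X\setminus F$. Each $x\in F$ has a Jordan neighborhood missing $y$, $z$ and the rest of $F$. The separation persists when $x$ is replaced by any point of this neighborhood, by invariance and because separation is a closed condition. Hence we may assume that $F$ consists of good points.

We say that a finite set $F'$ \emph{guards} a clopen set $P$ if no cell of $X\setminus F'$ crosses $P$. If $X\setminus F$ has a compact cell, then $F$ guards it. Otherwise every cell accumulates at $F$. By Lemma~\ref{lem:twosided}, there are then finitely many cells, and their closures form a clopen partition guarded by $F$. In either case, $F$ guards a nonempty proper clopen set. The clopen sets guarded by finite sets of good points form an invariant Boolean algebra, so every clopen set is of this kind. A point $x$ which is not good belongs to none of these finite sets. It therefore lies in a cell inside each of its clopen neighborhoods, which is absurd.

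For the last assertion, choose a Jordan set $J\ni x$ missing $D$, and $h_0\in G$ with $h_0(X\setminus J)\subset W$. Then $h_0^{-1}U\subset J$. Choose $k\in G_J$ with $kx\in h_0^{-1}U$, and put $h:=h_0k$.
\end{proof}

\subsection{Locally periodic subgroups}

The compact cells found in Proposition~\ref{prop:periodic} allow us to measure how far two pairs of points run together.

\begin{proposition}\label{prop:tree}
If $G$ is locally periodic, then it satisfies \textup{(S5)}.
\end{proposition}

\begin{proof}
For distinct $x,z$, let $\cC(x,z)$ be the set of cells of $X\setminus\{x,z\}$. We make two observations.

(a) Let $D$ be closed, $z\notin D$ and $m\geq1$. Then $z$ has a neighborhood $N$ such that the sets $\cC(x,z')$, for $x\in D$ and $z'\in N$, have $m$ members in common.

Indeed, choose $m$ compact members of $\cC(p,q)$ by Proposition~\ref{prop:periodic}. Choose disjoint Jordan neighborhoods $J_p$ of $p$ and $J_q$ of $q$ which miss them. These members are fixed pointwise by $G_{J_p}$ and $G_{J_q}$. Since guarding is a closed condition, they are guarded by $\{x,z'\}$ for all $(x,z')\in J_p\times J_q$. Being compact Jordan sets, they belong to $\cC(x,z')$. Now use Proposition~\ref{prop:basis} to move $D$ into $J_p$ and $z$ into $J_q$.

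(b) Let $N$ be an open set containing $u$ and $v$, which may coincide. For distinct $u',v'$ sufficiently near $u,v$, the number of members of $\cC(u',v')$ not contained in $N$ is bounded.

Indeed, $X\setminus N$ is covered by finitely many Jordan sets whose closures miss $u$ and $v$. Each of them lies in one such member.

We claim that $\{g\in G\mid gK\cap K\neq\emptyset\}$ is equicontinuous for every compact $K\subset X^{(3)}$. If not, there are $g_n\in G$ and sequences satisfying
\[
x_{i,n}\to x_i,\quad g_nx_{i,n}\to y_i,\quad z_n,z_n'\to z,\quad g_nz_n\to w,\quad g_nz_n'\to w',
\]
where $(x_1,x_2,x_3),(y_1,y_2,y_3)\in X^{(3)}$ and $w\neq w'$. After renumbering, $z\notin\{x_1,x_2\}$. After interchanging $z_n$ and $z_n'$ if necessary, $\{y_1,w\}\cap\{y_2,w'\}=\emptyset$. By (a),
\[
\#\bigl(\cC(x_{1,n},z_n)\cap\cC(x_{2,n},z_n')\bigr)\longrightarrow\infty.
\]
This number is unchanged when $g_n$ is applied. It is then bounded, by (b) for disjoint neighborhoods of $\{y_1,w\}$ and $\{y_2,w'\}$. This proves the claim.

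Let $L$ be the closure of $G$ in $\Homeo(X)$. By the claim and the Arzel\`a--Ascoli theorem, $L$ is locally compact and acts properly on $X^{(3)}$. It is second countable, and it is noncompact by extreme proximality. If $J$ is a Jordan set which is not dense, then $G_J$ fixes three points and has compact closure. So $J$ lies in one $L$-orbit, and $L$ is transitive by minimality. Theorem~\ref{thm:CD} now applies.
\end{proof}

\subsection{Generation of the commutator subgroup}

In the remaining case, we use a hyperbolic element of small support to produce Jordan sets consisting of two small distant pieces.

\begin{lemma}\label{lem:allopen}
If $G$ is not locally periodic, then every nonempty open set is a Jordan set.
\end{lemma}

\begin{proof}
Let $f\in G$ be hyperbolic of small support, with attractors $A$ and repellers $R$. Each basin is a Jordan set, being the union of the $f$-translates of a small Jordan neighborhood of its fixed point. Let $P$ be the union of a connected component of the intersection graph of the basins. It is a proper clopen $f$-invariant Jordan set. By Proposition~\ref{prop:basis}, Lemma~\ref{lem:open} (3) applies to $Y=P$ and $L:=\langle G_P,f\rangle$. Each basin lies in one proximality class. So $L$ acts minimally and proximally on $P$.

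Choose a Jordan set $J$ which is not dense and whose complement lies in a proper clopen subset of $P$. Some element of $L$ moves $R\cap P$ into $P\setminus\overline J$. After translating $J$, we therefore have
\[
X\setminus P\subset J,\qquad J\cap P\neq\emptyset,\qquad \overline J\cap R\cap P=\emptyset.
\]
The Jordan sets $f^nJ$ contain $X\setminus P$, and $f^nJ\cap P$ converges to a nonempty subset of $A$. Let $a$ be a point of this subset.

Let $U,W$ be disjoint nonempty open sets. By Proposition~\ref{prop:basis}, there is $h\in G$ with $ha\in U$ and $h((X\setminus P)\cup(A\setminus\{a\}))\subset W$. For large $n$, the Jordan set $hf^nJ$ lies in $U\cup W$ and meets both $U$ and $W$. Thus the Jordan subsets of any nonempty open set have connected intersection graph. They cover that set by Proposition~\ref{prop:basis}.
\end{proof}

\begin{proposition}\label{prop:generation}
If $G$ is not locally periodic, then $\sD(\cH)\subset G$.
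\end{proposition}

\begin{proof}
Let $O$ be nonempty and clopen. By Lemma~\ref{lem:allopen}, $G_O$ acts minimally on $O$. It acts proximally, since each $O\setminus\{x\}$ is a Jordan set. By Lemma~\ref{lem:extreme}, it contains an element of infinite order. So it is extremely proximal on $O$ by Lemma~\ref{lem:compress} (2).

Let $B,W_1,W_2$ be disjoint nonempty clopen sets. We obtain $h_i\in G_{B\cup W_i}$ with $h_iB\subset W_i$. Let $\tau$ be the transposition of $B$ and $h_1B$ defined by $h_1$. It agrees with $h_1$ on $\supp(h_2)$, so
\[
h_1h_2h_1^{-1}h_2^{-1}=\tau\cdot h_2\tau h_2^{-1}.
\]
The second factor is the transposition of $h_2B$ and $h_1B$. Hence $G$ contains the three-cycle $(B,h_1B,h_2B)$.

Let $\cK$ be the set of germs of the elements of $G$ of small support. Let $\gamma\in\cK$ be a germ of such an element $g$, and let $F$ be a finite set missing $s(\gamma)$ and $r(\gamma)$. By Lemma~\ref{lem:allopen}, there is $k\in G$, trivial near $s(\gamma)$ and $r(\gamma)$, with $kF\cap\supp(g)=\emptyset$. Then $k^{-1}gk$ has the germ $\gamma$ and is trivial near $F$. In particular, $\cK$ is closed under products. It is therefore a nontrivial wide open subgroupoid normalized by $G$, and $\cK=\cH$.

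Now consider any three-cycle $(B,\theta_1B,\theta_2B)$, and let $x\in B$. Choose distinct points $y_1,y_2$ outside $\{x,\theta_1x,\theta_2x\}$. For $i=1,2$, there is $g_i\in G$ which agrees with $\theta_i$ near $x$ and is trivial near $y_1$ and $y_2$. Take small clopen neighborhoods $W_j$ of $y_j$. For every nonempty clopen set $B'$ in a sufficiently small neighborhood of $x$, the group $G$ contains a three-cycle $(B',h_1B',h_2B')$ with $h_jB'\subset W_j$. It also contains the conjugates $(\theta_iB',h_1B',h_2B')$. These three elements generate the alternating group on five copies of $B'$, which contains $(B',\theta_1B',\theta_2B')$. By compactness, $B$ is a finite disjoint union of such sets $B'$. So $G$ contains every three-cycle.
\end{proof}

Propositions~\ref{prop:connected}, \ref{prop:tree} and~\ref{prop:generation} give the following.

\begin{theorem}\label{thm:main}
Let $G\subset\sF(\cH)$ be a Jordan subgroup satisfying neither \textup{(S1)} nor \textup{(S2)}, and let $Q$ be its Jordan factor. Then exactly one of the following holds.
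\begin{enumerate}
\item $Q$ is a circle.
\item $Q$ is a nondegenerate dendrite.
\item $Q=X$, and $G$ is locally periodic and satisfies \textup{(S5)}.
\item $Q=X$, and $G$ contains $\sD(\cH)$.
\end{enumerate}
\end{theorem}

\section{Germs at pairs of points}\label{sec:pairs}

We now drop the standing assumptions on $G$. The group $\sD(\cH)$ is doubly transitive on germs, by the extension property recalled in Section~\ref{sec:prelim}.

\begin{lemma}\label{lem:exclusion}
If $G\subset\sF(\cH)$ is doubly transitive on germs, then it satisfies none of \textup{(S1)--(S5)}.
\end{lemma}

\begin{proof}
Let $\cK\neq X$ be a wide open subgroupoid normalized by $G$, and let $\gamma'\in\cH$ have distinct source and range. Since $\cH$ is minimal and effective, there are $\gamma\in\cK$ with distinct source and range, and $\alpha\in\cH$ from $s(\gamma)$ to $s(\gamma')$. An element of $G$ with germs $\alpha$ and $\gamma'\alpha\gamma^{-1}$ conjugates $\gamma$ to $\gamma'$. Such arrows $\gamma'$ generate $\cH$, so $\cK=\cH$.

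The group $G$ acts minimally on $X^{(2)}$. Hence it preserves no closed equivalence relation other than equality and $X\times X$. This excludes (S2)--(S4). Under (S5), the elements which are trivial on a given nonempty open set fix a vertex, and so form an equicontinuous group. But $G$ has an element of small support with a contracting germ at a fixed point.
\end{proof}

Theorem~\ref{intro:jordan} follows from this lemma and Theorem~\ref{thm:main}. For Corollary~\ref{intro:maximal}, note that $M$ preserves one of the five structures. The stabilizer of that structure in $\Gamma$ does not contain $\sD(\cH)$, so it equals $M$.

\begin{proof}[Proof of Theorem~\ref{intro:pairs}]
Let $G$ be doubly transitive on germs. It is extremely proximal by Lemma~\ref{lem:compress} (2). By Theorem~\ref{thm:main} and Lemma~\ref{lem:exclusion}, it suffices to find one Jordan set which is not dense, since its translates are then arbitrarily small.

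Fix a cylinder $D=Z(\mu)\neq X$ and a point $x\notin D$. For each vertex $w$, choose a path $\kappa_w$ which extends $\mu$ and ends at $w$, taking $\kappa_w=\mu$ when $\mu$ ends at $w$. By induction on path length, $\cH|D$ is generated by the finitely many bisections $Z(\kappa_we,\kappa_{w'})$, where $e$ is an edge from $w$ to $w'$. Each of their arrows is a germ of an element of $G$ which is trivial near $x$. By compactness, there is a clopen set $C$ with $D\subset C\subset X\setminus\{x\}$ such that every arrow of $\cH|D$ is a germ of $L:=G_C$. Hence $L$ acts minimally on the open set $O:=LD\subset C$. It also contains an element $k$ whose powers contract a cylinder $B\subset D$ to a point $a\in B$.

Choose $h\in G$ with $hC\subset B$. Then $L':=hLh^{-1}$ lies in $G_B\subset L$. Let $N$ be the normal closure of $L'$ in $L$. Every arrow of $\cH|hD$ is a germ of $N$, so $N$ acts minimally on the open set $N(hD)$. The $L$-translates of this set are therefore equal or disjoint, and they cover $O$. The translate $J$ containing $a$ is invariant under $k$, so it contains $B$.

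For $l\in L$, the group $lL'l^{-1}$ is supported in $lJ$. It either lies in $G_J$ or acts trivially on $J$. These groups generate $N$, so $G_J$ acts minimally on $J$. Since $J\subset C$, this proves the first assertion.

For the second, the displayed set in the theorem is a subgroup of $\Gamma$ containing $M$. If it were $\Gamma$, then $M$ would be doubly transitive on germs and would contain $\sD(\cH)$.
\end{proof}

\section{A maximal subgroup outside the list}\label{sec:example}

We prove Theorem~\ref{intro:exotic}. The construction transports an auxiliary Cantor set along a tree by partial homeomorphisms, much as in the systems of partial isometries of Rips theory.

Let $\Lambda$ be the free group on $v_1,\dots,v_m,e_1,e_2,p$, and let $\cT$ be its Cayley tree. Put $X:=\partial\cT$ and $\cH:=X\rtimes\Lambda$. This is the groupoid of the irreducible shift of reduced words. For a letter $s$ and $u\in\Lambda$, let $C(u,s)$ be the set of ends beyond the edge from $u$ to $us$.

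Put $Y:=\{0,1\}^{\N}$. Let $\phi_{v_1},\dots,\phi_{v_m}$ generate Thompson's group $V$ on $Y$. Let $\phi_{e_1}$ and $\phi_{e_2}$ be the identity, and let $\phi_p(y):=0y$. Put $\phi_{s^{-1}}:=\phi_s^{-1}$, so that $\dom\phi_{p^{-1}}=0Y$. For a reduced word $w=s_1\cdots s_n$, put $\phi_w:=\phi_{s_n}\circ\dots\circ\phi_{s_1}$, a partial map.

The relations $(u,y)\sim(us,\phi_s(y))$ generate a $\Lambda$-invariant equivalence relation on $\Lambda\times Y$. We call its classes \emph{leaves}. Each leaf projects bijectively onto a subtree, and we say that it \emph{reaches} the ends of that subtree. Two distinct ends are \emph{linked} if some leaf reaches both. Let $G\subset\sF(\cH)$ be the stabilizer of the set of linked pairs. It contains $\Lambda$.

The ends of the axis of $e_1$ are linked. On the other hand, let $w$ be a word in the $v_j^{\pm1}$ such that $\phi_w$ exchanges $0Y$ and $1Y$. Then $\phi_{pwp^{-1}}$ is empty, so the linked pairs are not dense in $X^{(2)}$. Hence $\sD(\cH)\not\subset G$.

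\begin{lemma}\label{lem:swap}
Suppose that $C(u,s)$ and $C(u',s)$ are disjoint, and that $(u,y)\sim(u',y)$ for all $y\in\dom\phi_s$. Then the transposition $\tau$ of these two sets defined by $\gamma:=u'u^{-1}$ belongs to $G$.
\end{lemma}

\begin{proof}
On each of $C(u,s)$, $C(u',s)$ and the rest of $X$, the map $\tau$ agrees with an element of $\Lambda$. So it preserves linked pairs inside each piece. A leaf reaching two different pieces contains $(u,y)$ and $(u',y)$ for some $y\in\dom\phi_s$. It is therefore invariant under $\gamma$, and the set of ends it reaches is invariant under $\tau$.
\end{proof}

\begin{proposition}\label{prop:exotic}
The group $G$ satisfies none of \textup{(S1)--(S5)}.
\end{proposition}

\begin{proof}
Put $\Lambda_0:=\langle e_1,e_2\rangle$. Let $E$ be a closed invariant equivalence relation containing a pair $(x,z)$ with $x\neq z$. Choose $u,s$ with $x\in C(u,s)$ and $z\notin C(u,s)$. Choose $t\in\{e_1^{\pm1},e_2^{\pm1}\}$ with $t\neq s$ and $z\notin C(u,t)$. Lemma~\ref{lem:swap} applies to $u'=uw$ for every reduced word $w\in\Lambda_0$ which begins with $t$ and does not end with $s^{-1}$. The resulting transpositions fix $z$. By closedness, $z$ is equivalent to every point of $u\partial\Lambda_0\cap C(u,t)$. Since $\Lambda_0$ acts minimally and proximally on $\partial\Lambda_0$, each translate of $\partial\Lambda_0$ lies in one $E$-class.

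For $s\in\{v_1,\dots,v_m,p\}$ and $n\geq1$, put $u_n:=use_1^ns^{-1}$. Then $(u,y)\sim(u_n,y)$ for all $y\in Y$. So $G$ contains the transposition $\tau_n$ of $C(u,e_1)$ and $C(u_n,e_1)$. It is trivial on $C(u,e_2)$, and $\tau_nC(u,e_1)$ converges to the point $use_1^\infty$. Hence $u\partial\Lambda_0$ and $us\partial\Lambda_0$ lie in the same class. Thus one class contains all translates of $\partial\Lambda_0$, and $E=X\times X$. This excludes (S2)--(S4). The involutions $\tau_n$ are trivial on a common open set and are not equicontinuous, which excludes (S5).

Let $\cK\neq X$ be a wide open subgroupoid normalized by $G$. It contains the germs of some $\gamma\in\Lambda$ over a nonempty open set $O$ with $\gamma O\cap O=\emptyset$. For $g\in G_O$ and $x\in O$, conjugating $[\gamma,x]$ by $g$ gives $[\gamma,x][g,x]^{-1}$. So $\cK$ contains all germs of $G_O$. Since $\Lambda$ is extremely proximal on $X$, it contains all germs of all elements of $G$ of small support.

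Let $N$ be the normal subgroup of $\Lambda$ consisting of the elements whose germs all lie in $\cK$. Let $\gamma\neq1$ be a reduced word which neither begins with $s$ nor ends with $s^{-1}$. Suppose that $\phi_\gamma$ is defined and equal to the identity on $\dom\phi_s$. Lemma~\ref{lem:swap} gives a transposition $\tau\in G$ of $C(1,s)$ and $C(\gamma,s)$. Both $\tau$ and $\gamma^{-1}\tau$ have small support, so $\gamma\in N$.

Taking $s=p$, we get $e_1,e_2\in N$. Taking $s=p^{-1}$, we get every word $w$ in the $v_j^{\pm1}$ for which $\phi_w$ is trivial on $0Y$. Since $V$ is simple, all $v_j$ belong to $N$. Finally, choose such a word $w$ with $\phi_w(0y)=00y$ for all $y$. Taking $s=e_1$ gives $pwp^{-2}\in N$, and hence $p\in N$. Thus $N=\Lambda$ and $\cK=\cH$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:exotic}]
The group $\Gamma:=G\,\sD(\cH)$ is finitely generated, and $G\neq\Gamma$. So $G$ lies in a maximal subgroup $M$ of $\Gamma$. If $M$ contained $\sD(\cH)$, it would equal $\Gamma$. Each of (S1)--(S5) passes to subgroups, so $M$ satisfies none of them by Proposition~\ref{prop:exotic}.
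\end{proof}

\end{document}
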